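\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\begin{document}
\title{Optimal two-dimensional optical orthogonal codes of every weight above a polynomial threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Optical orthogonal codes supply the signature patterns of optical code-division multiple access. We determine the exact number of codewords of an optimal two-dimensional $(m\times n,k,1)$ optical orthogonal code for every weight $k\ge3$ and all $m,n$ with $mn\ge k^C$, where $C$ is an absolute constant. We also show that a cyclic Steiner system $S(2,k,v)$ exists for every $v\equiv1,k\pmod{k(k-1)}$ with $v\ge k^C$. The main step is a construction, for every large length $v$, of a nearly perfect code whose weight is a fixed power of $v$.
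\end{abstract}

\section{Introduction}

In optical code-division multiple access each user is identified by a sparse pattern of pulses, and the patterns must remain distinguishable under all time shifts. Optical orthogonal codes \cite{csw,yk} formalize this requirement.

\begin{Definition}
A {\em two-dimensional $(m\times n,k,1)$ optical orthogonal code}, or $2$-D $(m\times n,k,1)$-OOC, is a family of $m\times n$ $(0,1)$-matrices of weight $k$, called {\em codewords}, such that
$\sum_{i,j}a_{ij}b_{i,j+\tau}\le1$
for all codewords $(a_{ij}),(b_{ij})$ and all $\tau\in\Z_n$, unless the two codewords are equal and $\tau=0$. For $m=1$ it is a $1$-D $(n,k,1)$-OOC.
\end{Definition}

Write $\Phi(m\times n,k,1)$ for the maximum number of codewords. A code attaining it is \emph{optimal}. The basic upper bound is the Johnson bound.

\begin{Lemma}[\cite{yk}]
$\Phi(m\times n,k,1)\le J(m\times n,k,1):=\left\lfloor\frac mk\left\lfloor\frac{mn-1}{k-1}\right\rfloor\right\rfloor$.
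\end{Lemma}

Weight three was settled for $m=1$ in \cite{bw,csw} and for odd $n$ in \cite{wsy}. Shan, Wang, Chang and Wang recently completed it.

\begin{Lemma}[\cite{swcw}]\label{three}
$\Phi(m\times n,3,1)=J(m\times n,3,1)$, except in five explicit families of pairs $(m,n)$, where it is smaller by one.
\end{Lemma}

Weight four is settled for $m=1$ \cite{zcf}. For each fixed $k$, Chee \cite{chee} proved that $\Phi=(1-o(1))J$ as $mn\to\infty$. Exact results for general $k$ concern special parameters, and require them to be huge.

For $n=1$ the codes are packings. Their maximum size for large $m$ follows from work of Wilson \cite{w75} and of Caro and Yuster \cite{cy}. The explicit thresholds for Steiner systems include Chang's $\exp(\exp(k^{k^2}))$ \cite{chang} and Keevash's $k^{O(k^7)}$ \cite{k2}. For $m=1$, Wilson \cite{w72} obtained perfect codes of prime length $n\equiv1\pmod{k(k-1)}$ when $n>\binom k2^{k(k-1)}$. The improved bound in \cite{bp} is still superexponential. Finite geometries give short codes for special weights, and \cite{fr} reports recent computer searches.

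We treat all weights and all shapes, with a threshold polynomial in $k$. Put $\iota=\gcd(n,2)$, and define integers $J^*$ and $b$ by
\[
m\left\lfloor\frac{mn-\iota}{k-1}\right\rfloor=kJ^*+b,\qquad 0\le b<k.
\]
For even $n$ put $\omega(r)=\binom r2\frac n2+r\lfloor\frac n4\rfloor$. Let $\mu=1$ if $k-1$ divides $mn-\iota$ and one of the following holds:
\begin{enumerate}
\item[(E1)] $0<bn<k-1+\iota$;
\item[(E2)] $k$ is odd, $n$ is even, $bn\in\{0,k+1\}$, and $\omega(m)-\omega(b)$ is odd.
\end{enumerate}
Let $\mu=0$ otherwise.

\begin{Theorem}\label{main}
There is an absolute constant $C$ such that
\[\Phi(m\times n,k,1)=J^*-\mu\]
for all $k\ge3$ and all positive integers $m,n$ with $mn\ge k^C$.
\end{Theorem}

\begin{Theorem}\label{cyclic}
For all $k\ge3$ and all $v\ge k^C$ with $v\equiv1$ or $k\pmod{k(k-1)}$, there is a cyclic Steiner system $S(2,k,v)$.
\end{Theorem}

For $k=3$, conditions (E1) and (E2) give exactly the exceptions in Lemma \ref{three}. The case $n=1$ contains Wilson's theorem on Steiner systems with a polynomial threshold. Our $C$ is very large and we do not compute it. No exponent below $2$ is possible, since for $n=1$ and $m=o(k^2)$ a code has only $O(m/k)$ codewords.

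The chief difficulty is that $n$ is arbitrary. Semi-random methods are not available for weights as large as a power of $mn$, while algebraic constructions need special group orders.

Section 2 restates the problem in terms of differences. Section 3 proves the upper bound and finds the leaves of optimal codes. Section 4 decomposes nearly complete graphs of polynomial order. Section 5, the core of the paper, constructs nearly perfect codes of arbitrary length. Section 6 converts them into exact codes of weight $k$, and Section 7 proves the two theorems.

\section{Set-theoretic description}

Let $I_m=\{0,\dots,m-1\}$ and $v=mn$. We identify a codeword with its support in $I_m\times\Z_n$. The sets $\{i\}\times\Z_n$ are the \emph{rows}, and $\Z_n$ acts by translating the second coordinate.

A \emph{difference} is an orbit of unordered pairs. It is \emph{pure} if its pairs lie in one row, and \emph{mixed} otherwise. For even $n$, the $m$ pure differences $n/2$ are \emph{short}. All other differences are \emph{full}. A family of $k$-sets is an OOC exactly when the pairs inside its members lie in distinct full differences.

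Let $\mathcal K(m,n)$ be the graph formed by all full differences. It is regular of degree $v-\iota$. A subgraph is \emph{invariant} if it is a union of differences. Its degree is then constant on each row, and the $m$ row degrees sum to twice its number of differences. A code \emph{covers} the union of its differences, and the rest of $\mathcal K(m,n)$ is its \emph{leave}.

For even $n$, a difference is \emph{odd} if the second coordinates of its pairs have opposite parity. The graph $\mathcal K(m,n)$ has $\omega(m)$ odd differences. A codeword with $j$ odd second coordinates has $j(k-j)$ of them, an even number if $k$ is odd. So the graph covered by a code is admissible in the following sense.

\begin{Definition}
An invariant subgraph of $\mathcal K(m,n)$ is {\em admissible} if its degrees are divisible by $k-1$, its number of differences is divisible by $\binom k2$, and, when $k$ is odd and $n$ is even, its number of odd differences is even.
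\end{Definition}

\begin{Remark}\label{fold}\rm
Identify $(i,x)$ with $i+mx\in\Z_v$. If $B$ runs over a $1$-D $(v,K,1)$-OOC, then the sets $B+j$, $j\in I_m$, form a $2$-D $(m\times n,K,1)$-OOC covering the same pairs \cite{am}.
\end{Remark}

\section{Improved upper bounds and optimal leaves}

Let $s$ be the remainder of $v-\iota$ modulo $k-1$. The complement of an admissible graph with $\binom k2(J^*-j)$ differences has row degrees
\begin{equation}\label{leave}
s+(k-1)c_i,\qquad\text{where } c_i\ge0\ \text{ and }\ \sum_ic_i=b+jk.
\end{equation}
The sum of these degrees is even, since $m(v-\iota)$ is even.

\begin{Lemma}\label{upper}
$\Phi(m\times n,k,1)\le J^*-\mu$ whenever $mn>k+1$.
\end{Lemma}

\begin{proof}
By \eqref{leave}, $j\ge0$. Suppose that $j=s=0$. If $b>0$, the leave is nonempty and lies in at most $b$ rows, so $bn-\iota\ge k-1$. This excludes (E1). If $n$ is even and $bn\in\{0,k+1\}$, the leave must be a copy of $\mathcal K(b,n)$. The code then has $\omega(m)-\omega(b)$ odd differences, which excludes (E2).
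\end{proof}

\begin{Lemma}\label{leaves}
If $v\ge k^{10}$, there is an admissible graph with $\binom k2(J^*-\mu)$ differences whose complement in $\mathcal K(m,n)$ has maximum degree at most $2k^2$.
\end{Lemma}

\begin{proof}
Put $b'=b+\mu k$. We need an invariant graph $L$ satisfying \eqref{leave} with $j=\mu$. If $k$ is odd and $n$ is even, its number of odd differences must also have the parity of $\omega(m)$. If $s=b'=0$, take $L$ empty. The parity is right because (E2) fails. From now on $L$ is nonempty.

Suppose that $n\ge8k^2$. Take $c_0=b'$. Pair up the rows of odd degree by mixed differences, and complete the degrees by pure differences. Each row has at least $k^2$ pure differences of each parity when $n$ is even, so the parity of $L$ can be chosen freely.

Suppose that $n<8k^2$, so $m>5k^2$. If $s>0$, the Erd\H os--Gallai theorem gives a simple graph on the rows with $b$ degrees $s+k-1$ and all other degrees $s$. Replace each edge by any mixed difference between its two rows. The parity is again free.

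If $s=0$, then $b'n-\iota\ge k-1$, and we take a $(k-1)$-regular subgraph of $\mathcal K(b',n)$. By the identification in Remark \ref{fold}, this graph is a circulant on $\Z_{b'n}$. Choose $\lfloor(k-1)/2\rfloor$ of its classes $\pm d$ of degree two. If $k$ is even, then $b'$ is even and we add an invariant perfect matching. For odd $n$ this is the class $b'n/2$. For even $n$ it consists of the pairs $\{2i,2i+1\}$, and we avoid choosing $\pm1$.

It remains to arrange the parity when $k$ is odd and $n$ is even. If $b'n=k+1$, then $\mu=0$ and the parity is right. Otherwise we can choose $\pm1$ and omit $\pm(b'+1)$. Exchanging the difference of $\{0,1\}$ for that of $\{0,b'+1\}$ then reverses the parity and preserves all degrees.
\end{proof}

\section{Auxiliary designs}

A graph is \emph{decomposable} if its edges can be partitioned into $k$-cliques, called \emph{blocks}. It is \emph{divisible} if its degrees are multiples of $k-1$ and its number of edges is a multiple of $\binom k2$. A TD$(k,t)$ is a decomposition of the complete $k$-partite graph with parts of size $t$. By permuting within the parts, any given transversal can be made a block. A $k$-partite graph is \emph{balanced} if each vertex has equally many neighbours in all the other parts.

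In this section and in Section 6, $q\ge k$ is a prime and $N=q^d$, where $d$ is a constant. The constants hidden in $O(\cdot)$ and $q^{O(1)}$ never depend on $k$, $q$ or $d$. Thus each inequality $q^{O(1)}\le N$ holds once $d$ is large. We take $d$ that large, and then $q$ large in terms of $d$.

Fix distinct $t_1,\dots,t_k\in\F_q$. For an $\F_q$-space $V$, a \emph{line} is a polynomial $h=h_0+h_1X$ with coefficients in $V$. The blocks $(h(t_1),\dots,h(t_k))$ form the \emph{linear} TD$(k,|V|)$.

\subsection{Packings with sparse leaves}

A \emph{$K$-packing} is a family of $K$-sets in which no pair occurs twice.

\begin{Lemma}\label{pack}
There is an absolute constant $\gamma\ge1$ such that, for all $K\ge3$ and $u\ge1$, some $K$-packing on $u$ points leaves at most $K^{\gamma+1}+K^2\log_2u$ pairs uncovered at each point.
\end{Lemma}

\begin{proof}
Chowla, Erd\H os and Straus \cite{ces} proved that there are at least $t^{1/91}/3$ mutually orthogonal Latin squares of every large order $t$. Hence a TD$(K,t)$ exists whenever $t\ge K^\gamma$. If $u\le K^{\gamma+1}$, take no blocks. Otherwise fill the parts of a TD$(K,\lceil u/K\rceil)$ inductively, and delete the surplus points together with their blocks. There are fewer than $K$ surplus points, so each remaining point loses fewer than $K^2$ pairs.
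\end{proof}

\begin{Lemma}\label{perm}
Let a $k$-packing and a graph $F$ of maximum degree $D$ be given on a union of at most $k$ parts of size $N$. The packing can be permuted within the parts so that each point lies in at most $q^4D$ blocks containing an edge of $F$.
\end{Lemma}

\begin{proof}
Equivalently, permute $F$, and do so at random. Split $F$ into at most $2D$ matchings. Fix a matching and a point $x$, and put $r=q^3$. At most one edge of the matching lands on $x$. The probability that $r$ other edges land in blocks through $x$ is at most $\binom{\lfloor kN/2\rfloor}{r}(2k/N)^r\le(ek^2/r)^r\le2^{-r}$. Take a union bound over the matchings and points.
\end{proof}

\subsection{Transformers}

The next lemma gives transformers in the sense of \cite{bklo}. Its proof follows the splitting and elimination method of Keevash \cite{k2}. A \emph{signed graph} $M$ is a simple graph whose edges are divided into $M^+$ and $M^-$. It has \emph{degree zero} if each vertex has equal degrees in $M^+$ and $M^-$.

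\begin{Lemma}\label{trans}
Let $M$ be a signed graph on $R$. Suppose that $M$ has degree zero, or that $M=M^+$ is a balanced $k$-partite graph. Then there is a graph $A$ on $R$ and at most $q^{O(1)}|E(M)|$ new vertices, with no edge inside $R$, such that $A\cup M^+$ and $A\cup M^-$ are decomposable. Each $x\in R$ has degree at most $q^{O(1)}\deg_M(x)$ in $A$, and each new vertex has degree at most $q^{O(1)}$. In the second case, the partition extends to make $A$ a $k$-partite graph.
\end{Lemma}

\begin{proof}
We regard signed graphs and $k$-sets as integer functions on pairs.

\emph{Step 1.} In the second case, choose transversals so that each $x$ lies in $\deg_M(x)/(k-1)$ of them, and subtract them from $M$. What remains has degree zero between any two parts. So in both cases we are left with a sum of closed walks with alternating signs, in which $x$ occurs $O(\deg_M(x))$ times.

Call $xy-x'y+x'y'-xy'$ a \emph{square}. For a walk $x_1\dots x_{2\ell}$ take new vertices $y_1,\dots,y_{2\ell}$. The walk is a signed sum of the squares on $x_j,x_{j+1},y_{j+1},y_j$ for $j\in\Z_{2\ell}$ and those on $y_j,y_{j+1},y_{2\ell-j},y_{2\ell+1-j}$ for $1\le j<\ell$. With a new $(k-2)$-set $Z$, a square equals $xyZ-x'yZ+x'y'Z-xy'Z$.

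Thus $M$ is a signed sum of $O(|E(M)|)$ $k$-sets, in which each new vertex occurs $O(1)$ times. In the second case all of them can be made transversals. Call the vertices present so far \emph{early}.

\emph{Step 2.} Let $\Omega$ be the linear TD over $\F_q^2$, and let $T$ be the transversal $((t_i^2,t_i^3))_i$. Let $B_e\in\Omega$ be the block through the pair $e$ of $T$ in parts $i,j$. In part $l$ it differs from $T$ by
\[(t_l-t_i)(t_l-t_j)\,(1,\ t_l+t_i+t_j).\]
For $l\ne i,j$ this vector is nonzero and determines $\{i,j\}$. So the sets $B_e\setminus e$ are disjoint from $T$ and from one another.

Let $\Omega'$ be a TD on the same parts with $T$ as a block. Replace each $k$-set in our sum using the identity $T=\sum\Omega-\sum(\Omega'\setminus\{T\})$, in a copy whose vertices outside $T$ are new. An early pair $e$ now lies only in copies of blocks $B_e$, whose signs sum to $M(e)$. Any other pair lies in no $k$-set, or in exactly one of each sign.

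\emph{Step 3.} For each early pair $e$, match the $k$-sets through it in couples $+B,-B'$, leaving $|M(e)|$ unmatched. Note that $B\cap B'=e$. Extend $B\cup B'$ by new vertices to a complete $k$-partite graph with parts of size $q$, and take TDs $\Theta\ni B$ and $\Theta'\ni B'$ on it. Replace $B-B'$ by $\sum(\Theta'\setminus\{B'\})-\sum(\Theta\setminus\{B\})$.

This removes both occurrences of $e$. The other pairs of $B$ and $B'$ occur as before. Each remaining edge of the new graph occurs once with each sign, and occurs nowhere else by the disjointness in Step 2.

Now $k$-sets of equal sign are edge-disjoint. Let $A$ consist of the pairs occurring with both signs. The bounds are immediate from the construction.
\end{proof}

\subsection{Nearly complete graphs}

We use the linear TD as an algebraic template, an idea due to Keevash \cite{k1}. Conics keep the trades polynomial in size.

\begin{Lemma}\label{partite}
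A balanced $k$-partite graph $G$ with parts of size $N$, in which each vertex misses at most $q^{O(1)}$ edges to the other parts, is decomposable.
\end{Lemma}

\begin{proof}
Identify each part with $V=\F_q^d$, and call a line \emph{bad} if its block contains a non-edge. By Lemma \ref{perm} we may assume that each vertex is on $q^{O(1)}$ bad lines. The edges of $G$ on bad lines form a balanced graph $M$ of maximum degree $q^{O(1)}$.

Take $A$ from Lemma \ref{trans}, and a decomposition $\mathcal P$ of $A$. Each vertex lies in $q^{O(1)}$ blocks of $\mathcal P$, and $|\mathcal P|\le q^{O(1)}N$. Each block has at most one \emph{old} vertex, that is, a vertex of $G$.

Map each new vertex to a random point of its part. For $P\in\mathcal P$ let $(x_1,\dots,x_k)$ be its image, and choose a random polynomial $f_P=a_P+b_PX+w_PX^2$ over $V$. All choices are uniform and independent.

An \emph{index} is a triple $(P,g,\ell)$, where $g\in\F_q[X]$ is a monic quadratic and $\ell_1,\dots,\ell_k\in\F_q[X]$ have degree at most one, with $\ell_i=0$ unless $g(t_i)=0$. Each $P$ has at most $q^6$ indices. The line of an index is
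\[h=f_P-g\,w_P+\sum_i\ell_i\,\bigl(x_i-f_P(t_i)\bigr).\]
We claim that with positive probability these lines are distinct and none is bad.

The coefficients of $a_P$, $b_P$, $w_P$ and $x_i$ in $h$ are
\[1-\sum\ell_i,\qquad X-\sum t_i\ell_i,\qquad X^2-g-\sum t_i^2\ell_i,\qquad\ell_i.\]
If $P$ has no old vertex, the coefficients of the random vectors span $\langle1,X\rangle$. If $x_i$ is old, their span contains $1-\ell_i$ and $X-t_i$. So either $h$ is uniform on all $N^2$ lines, or $\ell_i(t_i)=1$ and $h$ is uniform on the $N$ lines through the old vertex. In both cases $h$ is bad with probability at most $q^{O(1)}/N$. Also, the lines of two indices with disjoint blocks coincide with probability at most $N^{-2}$.

Any two distinct indices give equal lines with probability at most $1/N$. This is clear unless every random vector has the same coefficient in both. If the blocks are equal, that would force the same $\ell$ and $g$. If the blocks differ, it forces $\sum\ell_i=1$ and $\sum t_i\ell_i=X$ for both indices. Each line then interpolates the image of an edge of its block. These edges are distinct and have the same new vertices with the same coefficients. Hence they are $xy$ and $x'y$ for distinct old vertices $x,x'$ in one part, and the lines differ.

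Each unwanted event depends on $O(1)$ random vectors. The events depending on a given vector have total probability at most $q^{O(1)}/N$. The Lov\'asz local lemma \cite{as} applies when, for each event, that event and those sharing a variable with it have total probability at most $1/8$. This proves the claim.

Fix $P$ and $g$, and let $U$ be the span of the vectors $x_i-f_P(t_i)$ with $g(t_i)=0$. As $\ell$ varies, the lines form a sub-TD on the cosets $f_P(t_i)-g(t_i)w_P+U$. Define $\psi_i(0)=x_i$, and $\psi_i(z)=f_P(t_i)-zw_P$ for $z\ne0$. The transversal $P_g=(\psi_i(g(t_i)))_i$ lies in these cosets. Replace the sub-TD by one having $P_g$ as a block. By the claim, this can be done for all $P$ and $g$ at once.

For fixed $P$, the $q^2$ blocks $P_g$ are edge-disjoint and are the image under $\psi$ of a TD$(k,q)$. Replace that TD by one containing the zero transversal, whose image is $(x_1,\dots,x_k)$. We now have a decomposition of $G-M$ containing the images of all $P\in\mathcal P$ as distinct blocks. Replace these by the image of a decomposition of $A\cup M$.
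\end{proof}

\begin{Lemma}\label{dense}
A divisible graph $G$ on $kN$ vertices, in which each vertex has at most $q^{O(1)}$ non-neighbours, is decomposable.
\end{Lemma}

\begin{proof}
Split the vertices into $k$ parts of size $N$. We remove edge-disjoint cliques until Lemma \ref{partite} applies.

\emph{Step 1.} Pack each part using Lemmas \ref{pack} and \ref{perm}, and discard the blocks containing non-edges. Choose $\Delta=q^{O(1)}$ with $\Delta\ge q^8$, such that each vertex has at most $\Delta/2$ uncovered pairs in its part and at most $\Delta$ non-neighbours. Discard each remaining block independently with probability $q^6\Delta/N$, and remove the surviving blocks from $G$. By Chernoff's inequality, we may assume that every vertex now has $q^6\Delta\pm\Delta$ neighbours in its own part. The graph is still divisible.

\emph{Step 2.} Let $e_i$ count the edges inside part $i$, and $e_{ij}$ those between parts $i$ and $j$. A $k$-set has \emph{type} $(i,j)$ if it has two vertices in part $i$, none in part $j$, and a \emph{single} vertex in each other part. We shall extend each inside edge to a clique, using $a_{ij}$ cliques of type $(i,j)$.

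The numbers $\sigma_i=(2e_i+\sum_je_{ij})/(k-1)$ and their mean $\sigma$ are integers by divisibility. Put $s_{ij}=\sigma_i+\sigma_j-\sigma-e_{ij}$. Then $\sum_{j\ne i}s_{ij}=2e_i-\sigma_i+\sigma$, so $\sum_{i<j}s_{ij}=\sum_ie_i$. Split each $s_{ij}$ into nearly equal halves, and adjust the splits of the $s_{1i}$. This gives integers with
\[a_{ij}+a_{ji}=s_{ij},\qquad\sum_ja_{ij}=e_i,\qquad a_{ij}=\frac{q^6\Delta N}{2(k-1)}+O(k\Delta N).\]
Since $\sum_j(a_{ij}-a_{ji})=\sigma_i-\sigma$, such cliques use $\sum_le_l+\sigma_i+\sigma_j-2\sigma-s_{ij}$ edges between parts $i$ and $j$. They therefore leave the same number $\sigma-\sum_le_l$ of edges between any two parts.

\emph{Step 3.} Assign types to the inside edges at random, subject to these counts. For $x$ in part $l$ and $j\ne l$, let $y_j(x)$ be its number of neighbours in part $j$, minus the number of its inside edges whose type is not $(l,j)$. The sum of the $y_j(x)$ is congruent to $\deg(x)$ modulo $k-1$. So subtracting their mean gives an integer vector $y'(x)$ with sum zero.

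The number of edges of type $(l,j)$ at $x$ is hypergeometric, with mean $q^6\Delta/(k-1)+O(k\Delta)$ and variance at most $\Delta^2$. Hence we can fix an assignment with $\sum_x\|y'(x)\|_1=O(k^3\Delta N)<\min a_{ij}$.

Give $x$ a list of $\|y'(x)\|_1/2$ types $(i,j)$ with $i,j\ne l$, whose vectors $\mathbf e_i-\mathbf e_j$ sum to $y'(x)$. For part $l$, start with $a_{ij}$ copies of each type with $i,j\ne l$, and remove the listed ones. By the last sentence of Step 2, the vectors of the remaining copies sum to a constant vector, which must be zero. So these copies split into directed cycles. Distribute the cycles evenly among the lists of part $l$. Every list keeps its sum and has length $q^{O(1)}$.

\emph{Step 4.} For each part $l$ and each type not involving $l$, take a bijection between the inside edges of that type and its occurrences in the lists of part $l$. This supplies the single vertices of all the $k$-sets. Each vertex lies in $q^{O(1)}$ of them.

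A \emph{fault} is an occurrence of a pair that is a non-edge or also lies in another $k$-set. Choose the bijections to minimize the number of faults. A fault in a $k$-set $B$ involves a single vertex $x$. Exchange $x$ with the corresponding vertex of another $k$-set $B'$ of the same type. Only $q^{O(1)}$ choices of $B'$ would create a non-edge or a pair already in use, and there are at least $N$ choices. So some exchange reduces the number of faults. Hence there are none.

Remove these cliques. The rest is $k$-partite, and it is balanced by the choice of the lists. Apply Lemma \ref{partite}.
\end{proof}

\section{Constructions for nearly perfect $1$-D $(v,K,1)$-OOCs}

This section is independent of Sections 4.2 and 4.3. All implied constants in it are absolute.

\begin{Theorem}\label{near}
There is an absolute constant $c>0$ such that, for every large $v$ and every $3\le K\le v^c$, some $1$-D $(v,K,1)$-OOC has all but at most $v^{1-c}$ elements of $\Z_v$ as differences of two points of a codeword.
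\end{Theorem}

Here is the idea. A block is spread evenly around $\Z_v$, in twelve arcs. The residues of a difference modulo certain Singer numbers record where in its block the pair lies. These moduli need not divide $v$, so each of them has cuts on the circle, and its record is unreadable for pairs that cross the wrong number of cuts. We make sure that a record is never consulted for a pair at which it is unreadable.

\subsection{Colouring differences}

The first lemma plays the role of Wilson's lifting construction \cite{w75}. That construction allows arbitrary prescribed classes at exponential cost. For bounded rank the cost is polynomial.

\begin{Lemma}\label{lift}
Let $p$ be an odd prime, $e\in\{1,2\}$ and $Y=\F_p\times\F_p^{3r}\times\F_p^{3r}\times\F_p$. For $t\ne t'$, give the ordered pair $((t,A,B,w),(t',A',B',w'))$ the colour
\[\frac{\langle A-A',B-B'\rangle-(t-t')(w-w')}{(t-t')^e}.\]
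Let $(h_{aa'})$ be a square matrix over $\F_p$ of rank at most $r$, with $h_{a'a}=(-1)^eh_{aa'}$, and let $u_a\in\F_p$. Then there is a list of maps $a\mapsto y_a\in Y$ such that, whenever $u_a\ne u_{a'}$, the pair $(y_a,y_{a'})$ runs exactly once through the pairs of colour $h_{aa'}$.
\end{Lemma}

\begin{proof}
The matrix $G_{aa'}=(u_a-u_{a'})^eh_{aa'}$ is symmetric, with zero diagonal and rank at most $3r$. Choose vectors with $\langle A_a,B_{a'}\rangle=-G_{aa'}/2$. Then $\langle A_a-A_{a'},B_a-B_{a'}\rangle=G_{aa'}$. For $\alpha\in\F_p^*$, $s,s'\in\F_p^{3r}$ and $y\in Y$, put $t_a=\alpha u_a$ and
\[y_a=y+\bigl(t_a,\ t_as+A_a,\ t_as'+\alpha^eB_a,\ t_a\langle s,s'\rangle+\alpha^e\langle s,B_a\rangle+\langle A_a,s'\rangle\bigr).\]
The colour of $(y_a,y_{a'})$ is $\alpha^eG_{aa'}/(t_a-t_{a'})^e=h_{aa'}$. Given a pair of this colour, the first three components of its difference determine $\alpha,s,s'$. The colour fixes the fourth component, and then $y$ is determined.
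\end{proof}

For a prime power $Q$, Singer's theorem \cite{singer} gives a $(Q+1)$-set $S\subset\Z_{Q^2+Q+1}$ in which every nonzero residue is a difference exactly once.

\begin{Lemma}\label{colour}
There is an absolute constant $\gamma_1$ with the following property. Let $Q\ge p^{\gamma_1}$, $L=Q^2+Q+1$ and $\epsilon=\pm1$. There is a function $\chi$ to $\F_p$, defined on all but $O(L/p)$ elements of $\Z_L$, with $\chi(-y)=\epsilon\chi(y)$ and fibres of equal size, such that the following holds.

For every matrix $h$ of rank at most $96$ with $h_{a'a}=\epsilon h_{aa'}$, and all $u_a\in\F_p$, there is a list of at most $L/p$ maps $a\mapsto s_a\in S$ such that $s_a-s_{a'}$ runs through $\chi^{-1}(h_{aa'})$ whenever $u_a\ne u_{a'}$.
\end{Lemma}

\begin{proof}
Take $r=96$ and $(-1)^e=\epsilon$. By Lemma \ref{pack}, we can pack $S$ with copies of $Y$ that cover all but a proportion $O(1/p)$ of its pairs. Let $\chi(s-s')$ be the colour of $(s,s')$ in its copy, when this is defined. Concatenate the lists of Lemma \ref{lift} over the copies.
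\end{proof}

\subsection{Registers and states}

Let $Q$ be a power of $3$. For $0\le j<72$ put $Q_j=Q^{3^j}$ and $M_j=Q_j^2+Q_j+1$, and let $M=\prod_jM_j$. The $M_j$ are coprime to $6$. They are pairwise coprime, since $M_j\equiv3\pmod{M_i}$ for $i<j$.

Choose $Q$ as large as possible subject to $P:=v/(12M)\ge Q^{1/(2\gamma_1)}$, and let $p$ be the largest prime not exceeding $P$. Then $p=v^{\Theta(1)}$ and $Q\ge p^{\gamma_1}$. By Ingham's theorem on prime gaps \cite{ingham}, $P-p\le p^{2/3}$ for large $v$. Represent the Singer set modulo $M_j$ by a set $S_j\subset[0,M)$ of multiples of $M/M_j$.

Divide the $72$ indices into six \emph{groups} $g=0,\dots,5$, each made of three \emph{registers} $(g,1)$, $(g,2)$, $(g,3)$. A register has four entries, called \emph{bit}, \emph{index}, \emph{fine} and \emph{sign}. Let $\chi_j$ be given by Lemma \ref{colour} modulo $M_j$, with $\epsilon=-1$ for sign entries and $\epsilon=1$ for the others.

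Let $H=\{1,\dots,(p-1)/2\}$ and $\mathbf c\in\F_p^{72}$. A register is \emph{on} if its bit entry lies in $H$, and \emph{off} otherwise. Put $\sigma_g(\mathbf c)=0$ if the three registers of group $g$ are all on or all off. Otherwise let $\sigma_g(\mathbf c)$ be the unique $i\in\{1,2,3\}$ such that register $i+1$ is off and register $i+2$ is on, with register numbers read cyclically. Each of the four values comes from two of the eight patterns. The \emph{active} register of group $g$ is number $\sigma_g+1$. The point of this definition is the following property.

\begin{quote}
$(*)$\quad If $\sigma_g(\mathbf c)=i\ne0$, then changing register $(g,i)$ alters neither $\sigma_g$ nor the contents of the active register.
\end{quote}
Such disjoint cylinders in different directions are familiar from cube tilings; compare \cite{ls}.

Put $(f_0,\dots,f_5)=(1,1,1,3,3,2)$ and $(\kappa_0,\dots,\kappa_5)=(0,0,0,1,1,1)$. Then
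\begin{equation}\label{freq}
|f_ge/12-\kappa_g|\le1/4\qquad\text{for }e\in\{g,g+1\}.
\end{equation}
For each $\rho\in\{0,1,2,3\}^6$, choose integers $\beta_I=\beta_I(\rho)$, $I\in\Z$, such that $\beta_{I+12}=\beta_I+v$, $|\beta_I-Iv/12|\le M$, and
\[\beta_I\equiv vf_g^{-1}\left\lfloor\frac{f_gI}{12}+\frac{\rho_g+i}4\right\rfloor\pmod{M_j}\qquad\text{for all $j$ in register }(g,i).\]

\begin{Lemma}\label{twist}
For $e\in\{g,g+1\}$ and each $I$, there is a permutation $\pi_{g,e,I}$ of $\{0,1,2,3\}$ such that $\beta_{I+e}-\beta_I\equiv vf_g^{-1}\kappa_g\pmod{M_j}$ for every $j$ in a register $(g,i)$ with $i\ne\pi_{g,e,I}(\rho_g)$.
\end{Lemma}

\begin{proof}
Put $\psi_i=f_gI/12+(\rho_g+i)/4$ and $\delta=f_ge/12-\kappa_g$. The congruence holds if $\lfloor\psi_i+\delta\rfloor=\lfloor\psi_i\rfloor$. By \eqref{freq}, this can fail only if the fractional part of $\psi_i$ lies in $[3/4,1)$ when $\delta\ge0$, or in $[0,1/4)$ when $\delta<0$. Exactly one $i\in\{0,1,2,3\}$ satisfies this, and it depends bijectively on $\rho_g$.
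\end{proof}

For a \emph{level} $e\in\{0,\dots,6\}$, put $\Gamma_e=\{e-1,e\}\cap\{0,\dots,5\}$. Let $\mathcal I_e=\{0,\dots,11\}$ for $e\le5$, and $\mathcal I_6=\{0,\dots,5\}$. The \emph{state} of $\mathbf c$ at level $e$ is the pair $(I,\rho)$ with $I\in\mathcal I_e$ defined as follows.
\begin{itemize}
\item The index entry of the active register of group $\min(e,5)$ determines $I$ and all $\rho_g$ with $g\notin\Gamma_e$, through a fixed map whose fibre sizes differ by at most one.
\item For $g\in\Gamma_e$, the value $\rho_g$ is given by $\pi_{g,e,I}(\rho_g)=\sigma_g(\mathbf c)$.
\item At level $6$, the state is defined only if the sign entry of the active register of group $5$ lies in $H$.
\end{itemize}
The set $\mathcal V(e,I,\rho)$ of vectors with a given state has size $(1+O(1/p))\,p^{72}/(12\cdot4^6)$.

On this set, the \emph{right} entry is the fine entry of the active register of group $e$, and the \emph{left} entry is that of group $e-1$. At level $6$ we use the fine entry of register $(0,1)$ as the right entry. At level $0$ we use that of register $(5,1)$ as the left entry. These two positions are the same throughout $\mathcal V(e,I,\rho)$, and their values are unconstrained. Deleting them gives a set $\mathcal V'(e,I,\rho)$. Fix a set $Z$ of size $(1+O(1/p))\,p^{70}/(12\cdot4^6)$, with a surjection onto each $\mathcal V'(e,I,\rho)$.

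\subsection{The blocks}

\begin{Construction}\label{blocks}\rm
A block has points indexed by the pairs $a=(I,u)$ with $I\in\Z_{12}$ and $0\le u<p$. Fix $\rho$, $z\in Z$ and $0\le\varphi<p$.

For $a=(I+e,u)$ and $a'=(I,u')$ with $0\le e\le6$ and $I\in\mathcal I_e$, define $\mathbf h(a,a')\in\F_p^{72}$ as follows. Outside the right and left entries it is the image of $z$ in $\mathcal V'(e,I,\rho)$, except that at level $0$ the sign entries are multiplied by $u-u'$. Put $\theta=\lfloor(u+u')/2\rfloor$ and
\[(R,L)=\begin{cases}(\theta-\varphi,\ \theta)&\text{if $e=6$, or if $1\le e\le5$ and $u<\varphi\le u'$},\\(\theta,\ \theta-\varphi)&\text{otherwise}.\end{cases}\]
The right entry is $R$, and the left entry is $L+(p+1)/2$. Define $\mathbf h(a',a)$ by negating the sign entries of $\mathbf h(a,a')$. At level $0$ this agrees with the definition already given.

Sort the points into at most $48$ classes according to $I$, the parity of $u$, and whether $u<\varphi$. On a product of two classes, each coordinate $h_j$ is an affine function of $(u,u')$ over $\F_p$. So each matrix $h_j$ has rank at most $96$, and Lemma \ref{colour} gives a list of maps into $S_j$. For every choice of one map $s^j$ from each of the $72$ lists, take the block
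\[x_a=\beta_I+Mu+\sum_js^j_a\pmod v,\qquad a=(I,u).\]
\end{Construction}

There are at most $4^6|Z|\,p\,M/p^{72}$ blocks, each with $12p$ indexed points. So together they contain at most $(1+O(1/p))v$ ordered pairs.

For $y\in\F_p$ let $\|y\|$ be its distance from $0$ modulo $p$. For $0<x<p$ put $W(x)=\lfloor x/2\rfloor+\{0,\dots,p-1-x\}$. This set contains every $y$ with $\|y\|\ge x/2+2$.

\begin{Lemma}\label{swap}
Let $0<|x|<p$. Given $(R,L)\in\F_p^2$, there are $u,u',\varphi$ with $u-u'=x$ that produce it at level $e$, provided that one of the following holds:
\begin{enumerate}
\item[$(1)$] $e\le5$, $x>0$ and $R\in W(x)$;
\item[$(2)$] $1\le e\le5$, $x<0$ and $L\in W(|x|)$;
\item[$(3)$] $e=6$ and $L\in W(|x|)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\theta=\min(u,u')+\lfloor|x|/2\rfloor$. Hence $(\theta,\theta-\varphi)$ takes every value in $W(|x|)\times\F_p$. Moreover, $\theta-\varphi\notin W(|x|)$ exactly when $\min(u,u')<\varphi\le\max(u,u')$.

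Cases (1) and (3) follow at once. In case (2), solve $(\theta,\theta-\varphi)=(R,L)$ if $R\in W(|x|)$, and $(\theta,\theta-\varphi)=(L,R)$ otherwise. The condition $u<\varphi\le u'$ holds precisely in the second situation, as required.
\end{proof}

\begin{Lemma}\label{onto}
All but $O(vp^{-1/3})$ elements of $\Z_v$ are differences of two points of a block.
\end{Lemma}

\begin{proof}
By symmetry it suffices to treat $0<D<v/2$. Put $g=\lfloor12D/v\rfloor$ and $\xi=(D-gv/12)/M\in[0,P)$. Define $\mathbf c^*$ by $c^*_j=\chi_j(D-vf_{g'}^{-1}\kappa_{g'})$ for $j$ in group $g'$. Let $B$ be the fine entry of its active register in group $g$.

We discard $D$ in the following cases:
\begin{itemize}
\item $\mathbf c^*$ is undefined or has a zero sign entry;
\item some $\chi_j(D'-\beta_{I+e}+\beta_I)$ is undefined, where $D'\in\{D,v-D\}$ and $(e,I,\rho)$ is one of the $O(1)$ possible triples;
\item $\xi$ is within $2p^{2/3}$ of $0$, $P$ or $2\|B\|$.
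\end{itemize}
The first two cases exclude $O(v/p)$ values. For fixed $g$, the entry $B$ depends only on $D$ modulo $M$, and within a residue class $\xi$ advances in steps of one. So the third case excludes $O(Mp^{2/3})=O(vp^{-1/3})$ values.

Put $e=g$ if $2\|B\|>\xi$, and $e=g+1$ otherwise. If $e=6$ and the state of $\mathbf c^*$ is undefined, replace $D$ by $v-D$, keeping $\xi$. Since $f_5=2$ and $\kappa_5=1$, this negates the sign entries of group $5$ and preserves its other entries. Only group $5$ of $\mathbf c^*$ is used at level $6$. So in all cases we obtain a state $(I,\rho)$ at level $e$.

Put $D_0=D-\beta_{I+e}+\beta_I$ and $c_j=\chi_j(D_0)$. By Lemma \ref{twist}, in a group $g'\in\Gamma_e$ the vectors $\mathbf c$ and $\mathbf c^*$ differ at most in register $\sigma_{g'}(\mathbf c^*)$, and not at all if that value is $0$. By $(*)$, they have the same state and the same active registers in these groups. Thus $\mathbf c\in\mathcal V(e,I,\rho)$. Its right entry is $B$ if $e=g$, and its left entry is $B$ if $e=g+1$.

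Let $(s_j,s'_j)$ be the unique pair in $S_j$ with $s_j-s'_j\equiv D_0\pmod{M_j}$. Then
\[x=\frac1M\Bigl(D_0-\sum_j(s_j-s'_j)\Bigr)=\frac{D-ev/12}M+O(1)\]
is an integer. If $e=g$, then $x=\xi+O(1)>0$ and $\|B\|\ge x/2+2$. If $e=g+1$, then $|x|=P-\xi+O(1)>0$, with $x<0$ unless $e=6$. In this case $P-p\le p^{2/3}$ gives
\[\|B-(p+1)/2\|\ge p/2-\|B\|-1\ge|x|/2+2.\]
In both cases $|x|<p$ and Lemma \ref{swap} applies. It gives $u,u',\varphi$ with $u-u'=x$ that produce the right and left entries of $\mathbf c$.

Choose $z$ to produce the other entries. At level $0$ this requires dividing the sign entries by $x$, which is allowed because they are unconstrained there. Now $\mathbf h(a,a')=\mathbf c$ for $a=(I+e,u)$ and $a'=(I,u')$. By Lemma \ref{colour}, the $j$th list contains a map with $(s^j_a,s^j_{a'})=(s_j,s'_j)$. The resulting block has $x_a-x_{a'}=D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
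Call an ordered pair in a block \emph{bad} if another such pair has the same difference. Comparing Lemma \ref{onto} with the total number of pairs shows that only $O(vp^{-1/3})$ pairs are bad.

Let $K\le p^{1/(12\gamma)}$. Replace each block by the $K$-packing of Lemma \ref{pack} on its $12p$ indices. This loses $O(vp^{-1/2})$ pairs. Then discard every $K$-set containing a bad pair, which loses $O(K^2vp^{-1/3})=O(vp^{-1/6})$ more. The remaining sets form an OOC. Since $p=v^{\Theta(1)}$, the theorem follows.
\end{proof}

\section{Constructions for $2$-D $(m\times n,k,1)$-OOCs with a prescribed leave}

We return to the conventions of Section 4, and put $K=kq^d$.

\begin{Construction}\label{fill}
There are absolute constants $d$ and $q_0$ with the following property. Let $q\ge\max\{k,q_0,\ln^3v\}$ be prime and $v=mn\ge K$. Suppose that we are given
\begin{enumerate}
\item[$(1)$] a $2$-D $(m\times n,K,1)$-OOC whose leave has maximum degree at most $v/K$;
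\item[$(2)$] an admissible graph $G$ whose complement in $\mathcal K(m,n)$ has maximum degree at most $2k^2$.
\end{enumerate}
Then some $2$-D $(m\times n,k,1)$-OOC covers exactly $G$.
\end{Construction}

Call the codewords in (1) \emph{cells}. We shall cover the differences of $G$ outside the cells while leaving a divisible graph in each cell.

A \emph{slot} is a cell together with one of its points. Put $\lambda=v/K$, so that each row contains at most $2\lambda$ slots. A set of differences is \emph{sparse} if its maximum degree is at most $q^{O(1)}\lambda$ and, for each slot $(B,y)$, it contains at most $q^{O(1)}$ pairs of $B$ through $y$. The set $F_0$ of differences that lie outside $G$ or in no cell is sparse.

\subsection{Two lemmas}

\begin{Lemma}\label{place}
Let $F\supseteq F_0$ be sparse. Let $A$ be a graph whose vertices are points, called {\em roots}, together with at most $q^{O(1)}\lambda m$ {\em free} vertices of degree at most $q^{O(1)}$. Suppose that no edge joins two roots, and that the roots in each row have total degree at most $q^{O(1)}\lambda$. Then the free vertices can be mapped to points so that the edges of $A$ lie in distinct differences outside $F$, and these differences form a sparse set.
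\end{Lemma}

\begin{proof}
The \emph{load} of a row is the total degree in $A$ of the vertices placed in it. Place the free vertices in turn, stopping if some load exceeds a bound $\Lambda=q^{O(1)}\lambda$.

A point is allowed for the next vertex if two conditions hold. First, it differs from the placed vertices that are adjacent to this vertex or share a free neighbour with it. Second, the new edges lie in distinct unused differences outside $F$. The placed neighbours are then always distinct points, and the edges to two of them have the same difference for at most two positions. So at most $q^{O(1)}\lambda\le v/2$ points are excluded. Choose uniformly among the others.

Each vertex falls in a given row with conditional probability at most $2/m$. An edge from a placed vertex $x$ uses a pair of the cell $B$ through $y$ for at most
\[K\cdot\mathbf 1_{\{x,y\text{ in the same row}\}}+|B\cap\text{row}(x)|\]
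positions of its other end. So the conditional means sum to at most $q^{O(1)}\lambda$ for each row, independently of $\Lambda$, and to at most $4K\Lambda/v=q^{O(1)}$ for each slot.

If adapted variables lie in $[0,\Gamma]$ and their conditional means sum to at most $E$, their sum exceeds $3E$ with probability at most $e^{-E/\Gamma}$. Use this with $E\ge q\Gamma$ and a suitable $\Lambda$. A union bound over the at most $2v^2$ rows and slots completes the proof.
\end{proof}

The next statement is the decongestion lemma of Freedman and Hastings \cite{fh}. We include its short proof.

\begin{Lemma}\label{cycles}
The integer cycle space of a multigraph with $E\ge2$ edges is generated by cycles that use each edge $O(\log^2E)$ times in total.
\end{Lemma}

\begin{proof}
While a cycle remains, pass to the $2$-core and suppress the vertices of degree two. The result has a loop or has minimum degree at least three. So there is a cycle consisting of at most $g=O(\log E)$ suppressed paths. Record it, and delete one of these paths at random.

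A circulation is constant along the deleted path, so by induction the recorded cycles generate. Whenever an edge lies on the recorded cycle, it is deleted with probability at least $1/g$. Hence with positive probability no edge is recorded more than $2g\ln E+1$ times.
\end{proof}

\subsection{Proof of Construction \ref{fill}}

\emph{Step 1: walks.} Order the points of each cell, and join those at distance at most two in the order. Let $U$ be the set of all these edges. In each cell they form a connected graph containing a triangle. The graph covered by the cells has minimum degree above $v/2$, so it is connected. Hence the multigraph that $U$ induces on the rows is connected and not bipartite.

For each translate $xy$ of an edge of $U$, join $(x,+)$ to $(y,-)$ and $(y,+)$ to $(x,-)$. Let $\widehat U$ be the quotient of this graph by the subgroup $2\Z_n$. Each edge of $U$ gives at most four edges of $\widehat U$.

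A closed walk in $\widehat U$ lifts to a walk of even length from a point $x$ to a translate $x+2h$. Count its steps with alternating signs, positive when they go from $+$ to $-$. This gives a vector in $\Z^U$, and the map is additive on the cycle space. Take generating cycles from Lemma \ref{cycles}, with vectors $z_1,z_2,\dots$. Take $k(k-1)$ copies of a lifted walk for each. Every edge of $U$ is used $q^{O(1)}$ times.

Replace each step by a path of length three with the same ends, in the same translate of its cell. Each cell needs $q^{O(1)}K$ paths. We choose them greedily, avoiding inner points already used $q^{O(1)}$ times, so that their differences are distinct, lie outside $F_0$ and form a sparse set. Signs still alternate, and the signed degree at each slot is unchanged.

\emph{Step 2: switches.} Apply Lemma \ref{place}, avoiding these differences, to choose the following objects together.
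\begin{enumerate}
\item[(a)] For each difference of $G$ in no cell, a codeword through one of its pairs.
\item[(b)] For each walk with $2h\ne0$, a path of length three from $x+2h$ to $x+h$.
\item[(c)] If $k$ and $n$ are even, a clique $T$ on $k-1$ points, joined completely to a fixed point $y$ and to $y+1$.
\end{enumerate}
In (c) we shall use one of the codewords $T\cup\{y\}$ and $T\cup\{y+1\}$. They have the same row degrees, and their numbers of odd differences have opposite parity.

Close each walk in (b) by appending its path, followed by the translate of that path by $-h$. Each of the three new differences then occurs once with each sign. Every walk has now become a signed graph $M$ of degree zero. Take its graph $A$ from Lemma \ref{trans}, and place all these graphs by Lemma \ref{place}, avoiding all differences chosen so far.

The decompositions of $A\cup M^+$ and of $A\cup M^-$ both give codes. We call this pair of codes a \emph{switch}, and initially use the first. Let $D$ record, at each slot, the degree in the graph of pairs of its cell that belong to $G$ and are not yet covered. Flipping a switch that comes from $z_i$ adds the degree vector of $z_i$ to $D$.

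\emph{Step 3: divisibility.} By admissibility, the sum of $D$ over the slots of each row is divisible by $k-1$, and its total is divisible by $k(k-1)$. The incidence graph of rows and cells is connected. Solving along a spanning tree gives a vector $D'$ of multiples of $k-1$, with the same row sums as $D$ and with each cell sum divisible by $k(k-1)$.

In each cell, $D'-D$ has even sum and $U$ is connected and not bipartite. So $D'-D$ is the degree vector of some $z\in\Z^U$, and $z$ has degree zero at every row.

Suppose that $n$ is even. The sum of $z$ over odd edges has the parity of the sum of $D'-D$ over slots with odd second coordinate. Here $D$ contributes the number of uncovered odd differences of $G$. If $k$ is odd, this number is even by admissibility, and all entries of $D'$ are even. If $k$ is even, the other choice in (c) reverses the parity and allows the same $D'$. So we may assume that the sum of $z$ over odd edges is even.

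The vector $z$ is a sum of closed alternating walks in the row multigraph of $U$. The bipartite double cover of that multigraph is connected. So these walks can be joined into one by paths traversed in both directions. Lifted to points, this walk runs from some $x$ to a translate of $x$. The translation lies in $2\Z_n$: this is automatic for odd $n$, and follows from the last paragraph for even $n$. Thus the walk closes in $\widehat U$, and $z=\sum_ia_iz_i$ with $a_i\in\Z$.

For each $i$, flip $(a_i\bmod k(k-1))$ of the switches coming from $z_i$. The new degree vector is congruent to $D'$ modulo $k(k-1)$. So the uncovered graph in every cell is divisible. By sparseness, each of its vertices has $q^{O(1)}$ non-neighbours, and Lemma \ref{dense} decomposes it. The resulting blocks, together with the codewords from (a), (c) and the switches, cover every difference of $G$ exactly once.\qed

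\section{Main results}

\begin{Lemma}\label{all}
There is an absolute constant $C\ge10$ with the following property. If $mn\ge k^C$, then every admissible graph whose complement in $\mathcal K(m,n)$ has maximum degree at most $2k^2$ is covered exactly by a $2$-D $(m\times n,k,1)$-OOC.
\end{Lemma}

\begin{proof}
Take $c$ from Theorem \ref{near}, and $d,q_0$ from Construction \ref{fill}. Choose a prime $q$ between $v^{c/(d+1)}/2$ and $v^{c/(d+1)}$. If $C$ is large, then $v\ge k^C$ gives $q\ge\max\{k,q_0,\ln^3v\}$, and so $K=kq^d\le v^c$. Theorem \ref{near} and Remark \ref{fold} give a $2$-D $(m\times n,K,1)$-OOC whose leave has degree at most $v^{1-c}\le v/K$. Apply Construction \ref{fill}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound is Lemma \ref{upper}. Applying Lemma \ref{all} to the graph from Lemma \ref{leaves} gives a code with $J^*-\mu$ codewords.
\end{proof}

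\begin{proof}[Proof of Theorem \ref{cyclic}]
Take $m=1$ and $n=v$. If $v\equiv1\pmod{k(k-1)}$, then $v$ is odd and $\mathcal K(1,v)$ is admissible. The translates of the codewords from Lemma \ref{all} form the design.

If $v\equiv k\pmod{k(k-1)}$, let $H$ be the subgroup of order $k$ of $\Z_v$, and let $G$ consist of the differences outside $H$. If $v$ is even, then so is $k$, and hence $v/2\in H$ and no parity condition arises. The degree $v-k$ of $G$ is divisible by $k(k-1)$, so $G$ is admissible. The translates of the codewords from Lemma \ref{all}, together with the cosets of $H$, form the design.
\end{proof}

\end{document}
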